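\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\title{Solution-Free Sets Beyond the Greedy Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Ruzsa's problem of finding the largest subset of $\{1,\ldots,N\}$ with no nontrivial solution to a given translation-invariant linear equation. For an equation in $k$ variables, the greedy algorithm finds $\Omega(N^{1/(k-1)})$ elements.

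We first show that the greedy exponent is never the true one. For every $k\ge3$ we construct sets of size $N^{1/(k-2)-o(1)}$, and one set serves all equations with bounded coefficients at once. We then give a second construction, whose exponent does not depend on the number of variables. If one side of the equation has $s$ terms, it yields $N^{1/(5s-2)-o(1)}$ elements. This determines the worst-case exponent within a factor of $5$ for all $k$ and $s$.

As an application, we obtain codes of length $n$ and any fixed minimum distance $d\ge4$, over any fixed alphabet of size $q$, with redundancy $(d-3)\log_q(n)+O(\sqrt{\log n})$. This removes the term $\frac{1}{d-2}\log_q(n)$ from the bound of Yekhanin and Dumer. Whether the exponent of an equation always equals the reciprocal of its genus remains open.
\end{abstract}

\section{Introduction}
Sets of integers that avoid a linear equation are a standard ingredient in the construction of error-correcting codes and sparse hypergraphs. The two classical examples are sets without three-term arithmetic progressions \cite{Behrend} and Sidon sets, together with their generalization to $B_h$ sets \cite{BoseChowla}. Ruzsa \cite{Ruzsa} placed them in a common framework. Consider an equation
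\begin{equation}\label{eq_E}
E:\quad a_1x_1+\cdots+a_kx_k=0,
\end{equation}
where $k\ge3$ and the $a_i$ are nonzero integers with sum zero. Such an equation is called \emph{invariant}. Let $r_E(N)$ be the largest size of a subset of $\{1,\ldots,N\}$ in which $E$ has only trivial solutions. Ruzsa proved that
\begin{equation}\label{eq_ruzsa}
\Omega\big(N^{1/(k-1)}\big)\le r_E(N)\le O\big(N^{1/g}\big),
\end{equation}
where the \emph{genus} $g$ is the largest number of parts in a partition of the coefficients into groups with sum zero. He asked whether $r_E(N)=N^{1/g-o(1)}$ always holds.

The lower bound in \eqref{eq_ruzsa} comes from the greedy algorithm, and better constructions are known for several special equations. If one side of $E$ has a single term, Behrend's sphere construction gives $N^{1-o(1)}$. If all coefficients are $\pm1$, the sets of Bose and Chowla attain the upper bound. For equations in four variables, Ruzsa obtained the exponent $1/2$ by combining a parabola modulo a prime with either a quadratic nonresidue or a Behrend set. Haymaker, Tait and Timmons \cite{HTT} pointed out that this method does not automatically handle several equations together, because the relevant discriminants may fail to be nonresidues modulo the same prime.

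The closest earlier result for general $k$ comes from coding theory. Extended BCH codes of distance $d$ have redundancy about $(d-2)\log_q(n)$ when the alphabet is large. Following the work of Dumer on small distances \cite{Dumer}, Yekhanin and Dumer \cite{YD} lowered the coefficient to $d-3+\frac{1}{d-2}$. They showed that the minimum-weight words of a suitable BCH code lie on affine lines, and removed those words with a norm form. The columns of their parity-check matrices can be transferred to the integers, where they give the exponent $1/(k-2+\frac{1}{k-1})$.

In this paper, we prove two lower bounds that apply to arbitrary coefficients. If $s$ is the number of terms on the shorter side of $E$, then
\begin{equation}\label{eq_main}
r_E(N)\ge N^{\frac{1}{k-2}-o(1)}\qquad\text{and}\qquad r_E(N)\ge N^{\frac{1}{5s-2}-o(1)}.
\end{equation}
Both constructions have two layers. The first layer confines every nontrivial solution to a small family, and the second layer removes that family.

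For the first bound, we start from the same checks as \cite{YD}. They leave finitely many solutions up to affine maps, each described by algebraic numbers. We choose the prime so that its Frobenius element is complex conjugation. Only real algebraic numbers then matter, and they are handled by Behrend's construction in a number field. This extends Ruzsa's four-variable argument to every $k$, and avoids the difficulty described in \cite{HTT}. For the second bound, the first layer consists of quadratic measurements of the kind used in quantum state tomography \cite{Chen}. They force a solution to lie in an affine subspace of dimension $s-1$, however many variables it has.

We do not answer Ruzsa's question in full. What \eqref{eq_main} settles is that the greedy exponent is not optimal for any equation, and that the worst-case exponent is $\Theta(1/s)$, uniformly in $k$.

Section~\ref{sec_pre} fixes notation and reduces the problem to one about integer vectors. The two bounds in \eqref{eq_main} are proved in Sections~\ref{sec_k} and~\ref{sec_s}. Section~\ref{sec_opt} compares them with upper bounds, Section~\ref{sec_codes} gives the application to codes, and Section~\ref{sec_conc} lists open problems.

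\section{Preliminary}\label{sec_pre}
We write $[m,n]=\{m,\ldots,n\}$ and $[n]=[1,n]$. Logarithms without a subscript are natural. A solution $(x_1,\ldots,x_k)$ of \eqref{eq_E} is \emph{trivial} if $\sum_{i:\,x_i=u}a_i=0$ for every integer $u$. The \emph{height} of $E$ is $\sum_i|a_i|$. The \emph{side} of $E$ is the smaller of the numbers of positive and negative coefficients. After changing signs, we may assume that the side equals the number of negative coefficients.

It is convenient to merge the variables that take equal values.

\begin{definition}
A \emph{pattern} on a finite set $A$ is a nonzero function $\mu:A\to\Z$ with $\sum_u\mu(u)=0$. Its \emph{length} is the size of its support, and its \emph{height} is $\sum_u|\mu(u)|$. A point $u$ is \emph{negative} if $\mu(u)<0$. When $A\subseteq\Z^D$, a pattern is a \emph{relation} if $\sum_u\mu(u)u=0$.
\end{definition}

\begin{observation}\label{obs_merge}
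Suppose that $E$ has $k$ variables, height $H$ and side $s$. A nontrivial solution of $E$ in $A\subseteq\Z$ gives the relation $\mu(u)=\sum_{i:\,x_i=u}a_i$ on $A$. It has length at most $k$, height at most $H$, and at most $s$ negative points.
\end{observation}

\begin{example}
The equation $x_1+x_2+x_3-2x_4-x_5=0$ has height $6$, side $2$ and genus $2$. The solution $(7,7,3,7,3)$ is trivial. The solution $(1,3,5,2,5)$ is nontrivial, and its relation is $\mu(1)=\mu(3)=1$, $\mu(2)=-2$.
\end{example}

The next standard lemma allows us to work with vectors.

\begin{lemma}\label{lem_pack}
Let $H\ge2$ and $P\subseteq\prod_{j=1}^D[0,L_j-1]$. There is an injection $\iota$ from $P$ into $\big[\prod_{j=1}^D(HL_j)\big]$ such that every relation of height at most $H$ on $\iota(P)$ pulls back to a relation on $P$.
\end{lemma}
\begin{IEEEproof}
Put $Q_j=\prod_{i<j}(HL_i)$ and $\iota(u)=1+\sum_ju_jQ_j$. This is a mixed-radix expansion, so $\iota$ is injective and has the stated range. Let $\mu$ be a pattern on $P$ of height at most $H$ with $\sum_u\mu(u)\iota(u)=0$, and put $w_j=\sum_u\mu(u)u_j$. Then $|w_j|<HL_j$ and $\sum_jw_jQ_j=0$. If $j$ were the first index with $w_j\ne0$, then $HL_j$ would divide $w_j$. Hence every $w_j$ is zero.
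\end{IEEEproof}

From now on $k$, $s$ and $H$ are fixed, and implied constants may depend on them.

\section{Equations in $k$ variables}\label{sec_k}
This section has two parts. We first recover the greedy exponent with power sums. We then show that the last power sum can be dropped at a subpolynomial cost.

\subsection{A basic construction}
For a prime $p>H$ and a pattern $\mu$ on $\F_p$, let
\[
\sigma_j(\mu)=\sum_{x\in\F_p}\mu(x)x^j\in\F_p .
\]

\begin{observation}\label{obs_vdm}
If $\mu$ has height at most $H$ and $\sigma_1(\mu)=\cdots=\sigma_t(\mu)=0$, then $\mu$ has length at least $t+2$. Indeed, $\sigma_0(\mu)=0$ as well, the nonzero values of $\mu$ remain nonzero modulo $p$, and any $t+1$ of the vectors $(1,x,\ldots,x^t)$ are linearly independent.
\end{observation}

Take $t=k-1$ and apply Lemma~\ref{lem_pack} to the $p$ vectors $(x,\ldots,x^{k-1})$, with entries reduced to $[0,p-1]$. This gives a solution-free set of size $\Omega(N^{1/(k-1)})$. If we take $t=k-2$ instead, the only patterns left to exclude have length exactly $k$.

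\subsection{An improved construction}
We begin by showing that these patterns have finitely many shapes, and that the shapes are described by a polynomial independent of $p$.

\begin{lemma}\label{lem_rigid}
Let $a_1,\ldots,a_k$ be nonzero integers with sum zero, where $k\ge3$. There is a nonzero polynomial $f\in\Z[X]$ such that the following holds for all sufficiently large primes $p$. If $x_1,\ldots,x_k\in\F_p$ are distinct and $\sum_ia_ix_i^j=0$ for all $j\in[k-2]$, then
\[
f\left(\frac{x_3-x_1}{x_2-x_1}\right)=0 .
\]
\end{lemma}
\begin{IEEEproof}
Put $Y_1=0$ and $Y_2=1$, and define polynomials in $Y_3,\ldots,Y_k$ by
\[
F_j=\sum_{i=1}^ka_iY_i^j\quad(j\in[k-2]),\qquad \Delta=\prod_{1\le i<l\le k}(Y_l-Y_i).
\]
Let $Z\subseteq\C^{k-2}$ be the common zero set of the $F_j$, and let $V=\{y\in Z:\Delta(y)\ne0\}$. The Jacobian matrix at $y$ is $(ja_iy_i^{j-1})_{j\in[k-2],\,i\in[3,k]}$. For $y\in V$, this is a nonsingular Vandermonde matrix whose rows and columns have been multiplied by nonzero numbers. So every point of $V$ is isolated in $Z$. An algebraic set has finitely many isolated points, and hence $V$ is finite.

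Every automorphism of $\C$ permutes $V$. Therefore $\prod_{y\in V}(X-y_3)$ has rational coefficients. Let $f$ be a nonzero multiple of it with integer coefficients. Then $f(Y_3)\Delta$ vanishes on $Z$. By the Nullstellensatz, a power of $f(Y_3)\Delta$ lies in the ideal generated by the $F_j$ over $\C$, and hence over $\Q$. Clearing denominators, we obtain an identity
\begin{equation}\label{eq_null}
b\,\big(f(Y_3)\Delta\big)^{\nu}=\sum_{j=1}^{k-2}G_jF_j ,
\end{equation}
where $b$ and $\nu$ are positive integers and $G_j\in\Z[Y_3,\ldots,Y_k]$.

Now let $p>b$, and let $x_1,\ldots,x_k$ be as in the statement. We have $\sum_ia_i\varphi(x_i)=0$ for every polynomial $\varphi$ of degree at most $k-2$. So the elements $y_i=(x_i-x_1)/(x_2-x_1)$ satisfy $F_j(y)=0$ for all $j$, while $\Delta(y)\neq0$. Reducing \eqref{eq_null} modulo $p$ gives $f(y_3)=0$.
\end{IEEEproof}

\begin{example}\label{ex_shapes}
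For the coefficients $(-3,1,1,1)$, we may take $f=X^2+X+1$. It has no real root, and it has no root in $\F_p$ when $p\equiv2\pmod 3$. For the coefficients $(1,3,-2,-2)$, we may take $f=8X^2-12X+3$, whose roots $(3\pm\sqrt3)/4$ are real.
\end{example}

The two kinds of polynomials in Example~\ref{ex_shapes} are treated by different methods. All factors without real roots can be removed together by the choice of $p$.

\begin{lemma}\label{lem_primes}
Let $g_1,\ldots,g_t\in\Z[X]$ be irreducible over $\Q$, and suppose that none of them has a real root. There is a set $\cP$ of primes, meeting the interval $[x/2,x]$ for all large $x$, such that no $g_i$ has a root modulo any $p\in\cP$.
\end{lemma}
\begin{IEEEproof}
Let $K\subseteq\C$ be the splitting field of $g_1\cdots g_t$, and let $\tau\in\mathrm{Gal}(K/\Q)$ be the restriction of complex conjugation. We use two classical facts (see \cite{SL}). By Chebotarev's theorem, the number of primes $p\le x$ whose Frobenius class contains $\tau$ is $(\delta+o(1))x/\log x$, for some $\delta>0$. Moreover, for all but finitely many $p$, the number of roots of $g_i$ in $\F_p$ equals the number of its complex roots fixed by a Frobenius element at $p$. Since $\tau$ fixes no root of any $g_i$, we can take $\cP$ to be this set of primes, with finitely many removed.
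\end{IEEEproof}

For a factor with a real root, we carry out Behrend's construction \cite{Behrend} with algebraic digits.

\begin{lemma}\label{lem_behrend}
Let $g\in\Z[X]$ be irreducible over $\Q$, with a real root $\theta$. There is a constant $c$ such that, for every large prime $p$ and every root $\lambda\in\F_p$ of $g$, some set $S\subseteq\F_p$ of size at least $p\exp(-c\sqrt{\log p})$ contains no distinct $x_1,x_2,x_3$ with
\begin{equation}\label{eq_triple}
x_3=(1-\lambda)x_1+\lambda x_2 .
\end{equation}
\end{lemma}
\begin{IEEEproof}
Let $e$ and $\ell$ be the degree and the leading coefficient of $g$. The number $\omega=\ell\theta$ has the monic minimal polynomial $\ell^{e-1}g(X/\ell)\in\Z[X]$. So $R=\Z[\omega]$ is a subring of $\R$ with $\Z$-basis $1,\omega,\ldots,\omega^{e-1}$, and $\omega\mapsto\ell\lambda$ defines a surjective ring homomorphism $\pi:R\to\F_p$. Let $\|\alpha\|$ be the largest absolute value of a coordinate of $\alpha\in R$ in this basis. All constants below depend only on $g$.

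If $\alpha\ne0$ and $\pi(\alpha)=0$, then $\alpha R\subseteq\ker\pi$, so $p$ divides the index $[R:\alpha R]$. This index is the absolute determinant of multiplication by $\alpha$, which is $O(\|\alpha\|^e)$. Hence there is $c_1\in(0,1]$ such that
\begin{equation}\label{eq_lift}
\pi(\alpha)=0\ \text{ and }\ \|\alpha\|<c_1p^{1/e}\quad\Longrightarrow\quad\alpha=0 .
\end{equation}

Put $\Lambda(\alpha_1,\alpha_2,\alpha_3)=(\ell-\omega)\alpha_1+\omega\alpha_2-\ell\alpha_3$, and fix an integer $C\ge2$ with $\|\Lambda(\alpha_1,\alpha_2,\alpha_3)\|\le C\max_i\|\alpha_i\|$. Let $m=\lceil\sqrt{\log p}\,\rceil$, and let $B$ be the largest positive integer with $C(CB)^m\le c_1p^{1/e}$. It exists when $p$ is large. A \emph{digit} is an element of $R$ whose coordinates lie in $[0,B-1]$. For a vector $\delta=(\delta_0,\ldots,\delta_{m-1})$ of digits, let
\[
\alpha(\delta)=\sum_{j=0}^{m-1}\delta_j(CB)^j .
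\]
The map $\alpha$ is injective, and the coordinates of $\alpha(\delta)$ lie in $[0,(CB)^m-1]$. By \eqref{eq_lift}, the map $\pi\circ\alpha$ is injective too.

The sum $\sum_j\delta_j^2\in R$ has coordinates of size $O(mB^2)$, so it takes $O((mB^2)^e)$ values. Let $T$ be a largest set of digit vectors on which it is constant, and let $S=\pi(\alpha(T))$. We have $B\le\exp(\sqrt{\log p})$, and the maximality of $B$ gives $C(2CB)^m>c_1p^{1/e}$. Therefore
\[
|S|=\Omega\left(\frac{B^{em}}{(mB^2)^e}\right)\ge p\exp\big(-c\sqrt{\log p}\big).
\]

Suppose that distinct elements $x_i=\pi(\alpha(\delta^{(i)}))$ of $S$ satisfy \eqref{eq_triple}. Put $\Lambda_j=\Lambda(\delta^{(1)}_j,\delta^{(2)}_j,\delta^{(3)}_j)$. The element
\[
\Lambda\big(\alpha(\delta^{(1)}),\alpha(\delta^{(2)}),\alpha(\delta^{(3)})\big)=\sum_j\Lambda_j(CB)^j
\]
lies in $\ker\pi$, and its coordinates are smaller than $C(CB)^m$ in absolute value. So it is zero by \eqref{eq_lift}. Since $\|\Lambda_j\|<CB$, divisibility by $CB$ shows in turn that $\Lambda_0,\Lambda_1,\ldots$ all vanish. Thus $\delta^{(3)}=(1-\theta)\delta^{(1)}+\theta\delta^{(2)}$ in $\R^m$. These are three distinct collinear points on a Euclidean sphere, which is impossible.
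\end{IEEEproof}

We can now combine the three lemmas.

\begin{proposition}\label{prop_modp}
Fix $k\ge3$ and $H\ge2$. There are a constant $c>0$ and a set $\cP$ of primes, meeting $[x/2,x]$ for all large $x$, with the following property. For every $p\in\cP$ there is a set $S\subseteq\F_p$ of size at least $p\exp(-c\sqrt{\log p})$ on which no pattern $\mu$ of length at most $k$ and height at most $H$ satisfies
\[
\sigma_1(\mu)=\cdots=\sigma_{k-2}(\mu)=0 .
\]
\end{proposition}
\begin{IEEEproof}
There are finitely many $k$-tuples of nonzero integers with sum zero and height at most $H$. Let $f$ be the product of their polynomials from Lemma~\ref{lem_rigid}, and write $f$ as a nonzero integer times a product of polynomials in $\Z[X]$ that are irreducible over $\Q$. Apply Lemma~\ref{lem_primes} to the factors without real roots, and discard finitely many small primes. For $p\in\cP$, the polynomial $f$ then has at most $\deg f$ roots $\lambda_1,\ldots,\lambda_t$ in $\F_p$, and each of them is a root of a factor that has a real root.

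Let $S_i$ be the set given by Lemma~\ref{lem_behrend} for $\lambda_i$. Equation \eqref{eq_triple} is preserved by translation, so every translate of $S_i$ has the same property as $S_i$. If $b_1,\ldots,b_t$ are independent and uniform in $\F_p$, the expected size of $\bigcap_i(S_i+b_i)$ is $p\prod_i(|S_i|/p)$. Let $S$ be an intersection of at least this size, with $S=\F_p$ when $t=0$.

Suppose that a pattern $\mu$ as in the statement exists on $S$. By Observation~\ref{obs_vdm}, its support consists of exactly $k$ points $x_1,\ldots,x_k$. By Lemma~\ref{lem_rigid}, we have $(x_3-x_1)/(x_2-x_1)=\lambda_i$ for some $i$. This is \eqref{eq_triple}, which has no solution with distinct entries in $S_i+b_i$.
\end{IEEEproof}

\begin{theorem}\label{thm_k}
Fix $k\ge3$ and $H\ge2$. For all large $N$, there is a set $A\subseteq[N]$ with
\[
|A|\ge N^{\frac{1}{k-2}}\exp\big(-O(\sqrt{\log N})\big)
\]
in which every invariant equation with at most $k$ variables and height at most $H$ has only trivial solutions.
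\end{theorem}
\begin{IEEEproof}
Let $x=N^{1/(k-2)}/H$. Take $p\in\cP$ with $x/2\le p\le x$, and take $S$ from Proposition~\ref{prop_modp}. Let $P$ consist of the vectors $(u,u^2,\ldots,u^{k-2})$ for $u\in S$, with entries reduced to $[0,p-1]$. Reducing modulo $p$ shows that $P$ has no relation of length at most $k$ and height at most $H$. Since $(Hp)^{k-2}\le N$, the conclusion follows from Lemma~\ref{lem_pack} and Observation~\ref{obs_merge}.
\end{IEEEproof}

\section{Equations with few terms on one side}\label{sec_s}
The exponent in Theorem~\ref{thm_k} tends to zero as $k$ grows. For equations of side $1$, Behrend's construction shows that the number of variables has no effect on the exponent. In this section, we give a bound independent of $k$ for every side $s\ge2$.

\begin{remark}\label{rmk_cyclic}
Such a bound already follows from the classical neighborliness of the moment curve $(u,u^2,\ldots,u^{2s})$. Suppose that a relation on this curve has at most $s$ negative points, and let $\varphi(X)$ be the product of $(X-u)^2$ over these points. Then $\sum_u\mu(u)\varphi(u)$ is both zero and positive. By Lemma~\ref{lem_pack}, this gives the exponent $1/(2s^2+s)$. The neighborly embeddings of higher-dimensional manifolds in \cite{KW} also have a cost quadratic in $s$. Our aim is a linear cost.
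\end{remark}

Put $r=s-1$, and let $V=[0,B-1]^m$, where $m,B\ge2$ will be chosen later. For $v\in V$, $w\in[3,2m-1]$ and $l\in[0,r-1]$, define
\[
Q_{w,l}(v)=\sum_{\substack{1\le i<j\le m\\ i+j=w}}i^{\,l}v_iv_j .
\]
Let $\Phi(v)$ be the integer vector that lists all $v_i$, all $v_i^2$ and all $Q_{w,l}(v)$.

The next lemma is the real version of a construction in \cite{Chen}. The idea of placing a Vandermonde check on each anti-diagonal also appears in the array codes of Roth \cite{Roth}. We include the short proof.

\begin{lemma}\label{lem_matrix}
Let $M$ be a nonzero real symmetric $m\times m$ matrix with zero diagonal. Suppose that
\begin{equation}\label{eq_anti}
\sum_{i<j,\ i+j=w}i^{\,l}M_{ij}=0\qquad\text{for all }w\in[3,2m-1],\ l\in[0,r-1].
\end{equation}
Then the form $z^TMz$ is negative definite on some subspace of dimension $r+1$.
\end{lemma}
\begin{IEEEproof}
Let $w$ be the smallest value of $i+j$ with $M_{ij}\neq0$. Any $r$ of the vectors $(1,i,\ldots,i^{r-1})$ are linearly independent. So \eqref{eq_anti} gives indices $i_0<\cdots<i_r<w/2$ with $M_{i_a,w-i_a}\ne0$ for every $a$. The principal submatrix on the indices $i_0,\ldots,i_r,w-i_0,\ldots,w-i_r$ has the form
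\[
\begin{pmatrix}0&U\\U^T&W\end{pmatrix},\qquad U_{ab}=M_{i_a,w-i_b},
\]
where the first block vanishes because $i_a+i_b<w$. Likewise $U_{ab}=0$ for $a<b$, so $U$ is triangular and invertible. For $y\in\R^{r+1}$, put $x=-\frac12(U^T)^{-1}(W+I)y$. The value of the form at $(x,y)$ is $2x^TUy+y^TWy=-y^Ty$.
\end{IEEEproof}

We call a pattern on $V$ \emph{flat} if its support lies in the affine span of at most $s$ points of $V$.

\begin{lemma}\label{lem_flat}
Let $\mu$ be a pattern on $V$ with at most $s$ negative points. If $\sum_v\mu(v)\Phi(v)=0$, then $\mu$ is flat.
\end{lemma}
\begin{IEEEproof}
Let $u$ be a negative point, and let $L\subseteq\R^m$ be spanned by the differences $v-u$ with $v$ negative. Then $\dim L\le r$. Since $\sum_v\mu(v)=0$ and $\sum_v\mu(v)v=0$, we have
\[
M:=\sum_v\mu(v)vv^T=\sum_v\mu(v)(v-u)(v-u)^T .
\]
Hence, for every $z\in L^\perp$,
\begin{equation}\label{eq_pos}
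z^TMz=\sum_{v:\,\mu(v)>0}\mu(v)\langle v-u,z\rangle^2\ge0 .
\end{equation}
The quadratic entries of $\Phi$ show that $M$ has zero diagonal and satisfies \eqref{eq_anti}. Every subspace of dimension $r+1$ contains a nonzero vector of $L^\perp$, so Lemma~\ref{lem_matrix} forces $M=0$. Then every term in \eqref{eq_pos} vanishes for all $z\in L^\perp$. Therefore the support of $\mu$ lies in $u+L$.
\end{IEEEproof}

Flat patterns are few, so one more coordinate suffices to exclude them.

\begin{lemma}\label{lem_hash}
Let $K=2B^{rm}(3B^r)^H$. There are a set $V'\subseteq V$ with $|V'|\ge B^m/2$ and a function $h:V'\to[0,K-1]$ such that $\sum_v\mu(v)h(v)\ne0$ for every flat pattern $\mu$ of height at most $H$ supported in $V'$.
\end{lemma}
\begin{IEEEproof}
An affine subspace of dimension at most $r$ projects injectively onto a set of at most $r$ coordinates. So it contains at most $B^r$ points of $V$. A pattern of height at most $H$ in that subspace is a sum of $H$ terms, each of which is zero or a signed unit mass. Hence the number of flat patterns of height at most $H$ is at most
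\[
B^{sm}(2B^r+1)^H\le B^{sm}(3B^r)^H .
\]
Choose the values $h(v)$, for $v\in V$, independently and uniformly from $[0,K-1]$. A fixed pattern satisfies $\sum_v\mu(v)h(v)=0$ with probability at most $1/K$. So for some $h$, at most $B^m/2$ of these patterns satisfy this equality. Delete one point from the support of each of them.
\end{IEEEproof}

\begin{theorem}\label{thm_s}
Fix $s\ge2$ and $H\ge2$. For all large $N$, there is a set $A\subseteq[N]$ with
\[
|A|\ge N^{\frac{1}{5s-2}}\exp\big(-O(\sqrt{\log N\log\log N})\big)
\]
in which every invariant equation of side at most $s$ and height at most $H$ has only trivial solutions.
\end{theorem}
\begin{IEEEproof}
Let $P=\{(\Phi(v),h(v)):v\in V'\}$. By Lemmas~\ref{lem_flat} and~\ref{lem_hash}, the set $P$ has no relation of height at most $H$ with at most $s$ negative points. Its coordinates are nonnegative integers of four kinds:
\begin{itemize}
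\item $m$ coordinates smaller than $B$;
\item $m$ coordinates smaller than $B^2$;
\item fewer than $2rm$ coordinates smaller than $m^rB^2$;
\item one coordinate smaller than $K$.
\end{itemize}
Put $\kappa=1+2+4r+r=5s-2$. By Lemma~\ref{lem_pack} and Observation~\ref{obs_merge}, we obtain a set of at least $B^m/2$ positive integers with the required property. Its largest element is at most
\[
B^{\kappa m}\exp\big(O(m\log m+\log B)\big).
\]

Let $T=\sqrt{\log N\log\log N}$ and $m=\lceil\sqrt{\log N/\log\log N}\,\rceil$. Whenever $B\le N^{1/m}$, the last display is at most $B^{\kappa m}e^{CT}$ for a constant $C$. Take $B=\lfloor(Ne^{-CT})^{1/(\kappa m)}\rfloor$, which is at least $2$ for large $N$. The set then lies in $[N]$, and
\[
B^m\ge2^{-m}\big(Ne^{-CT}\big)^{1/\kappa}=N^{1/\kappa}e^{-O(T)} .
\]
\end{IEEEproof}

\begin{remark}
When $s=2$, a flat relation is supported on at least three collinear points. We can then omit $h$ and restrict $V$ to its most popular sphere about the origin, losing a factor of at most $mB^2$. This improves the exponent from $1/8$ to $1/7$.
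\end{remark}

\section{Optimality of the constructions}\label{sec_opt}
For $s\ge2$ and $k\ge2s$, define the worst-case exponent
\[
\gamma(k,s)=\inf_E\ \liminf_{N\to\infty}\frac{\log r_E(N)}{\log N},
\]
where $E$ ranges over the invariant equations with $k$ variables and side $s$. The upper bound in the next theorem is a special case of \eqref{eq_ruzsa}, and we include a direct proof.

\begin{theorem}\label{thm_opt}
For all $s\ge2$ and $k\ge2s$,
\[
\max\left\{\frac{1}{k-2},\frac{1}{5s-2}\right\}\le\gamma(k,s)\le\frac1s .
\]
\end{theorem}
\begin{IEEEproof}
The lower bounds are Theorems~\ref{thm_k} and~\ref{thm_s}. For the upper bound, let $w=k-2s+1$ and consider
\[
x_1+\cdots+x_{s-1}+wx_s=y_1+\cdots+y_{k-s}.
\]
Suppose that $A\subseteq[N]$ has only trivial solutions. To each subset $\{b_1<\cdots<b_s\}$ of $A$, assign the value $b_1+\cdots+b_{s-1}+wb_s\in[kN]$. Two different subsets with the same value give a solution, in which the largest element of the second subset is repeated $w$ times. This solution is nontrivial, because some integer occurs on only one side. Hence $\binom{|A|}{s}\le kN$.
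\end{IEEEproof}

The two bounds in Theorem~\ref{thm_opt} always differ by a factor less than $5$, and they coincide for $k=4$. With only the greedy bound and Remark~\ref{rmk_cyclic}, the ratio is $\min\{(k-1)/s,\,2s+1\}$, which is unbounded.

The same comparison applies to each individual equation whose genus equals its side. These are the sums, in disjoint variables, of equations of side $1$. For all of them, Theorem~\ref{thm_s} confirms the exponent predicted by Ruzsa up to a factor of $5$.

\section{A connection with nonbinary codes}\label{sec_codes}
Let $\Sigma_q=[0,q-1]$. The redundancy of a code $\mathcal{C}\subseteq\Sigma_q^n$ is $n-\log_q|\mathcal{C}|$. The difference of two nearby words can have any small coefficients, so a code needs a set that avoids many equations at once. Proposition~\ref{prop_modp} provides such a set.

\begin{theorem}\label{thm_codes}
For all fixed $q\ge2$ and $d\ge4$, there are codes in $\Sigma_q^n$ with minimum Hamming distance at least $d$ and redundancy at most
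\[
(d-3)\log_q(n)+O\big(\sqrt{\log n}\big).
\]
\end{theorem}
\begin{IEEEproof}
Apply Proposition~\ref{prop_modp} with $k=d-1$ and $H=(d-1)(q-1)$. Let $x=2n\exp(2c\sqrt{\log n})$, and take $p\in\cP$ with $x/2\le p\le x$. For large $n$ we have $\sqrt{\log p}\le2\sqrt{\log n}$, so $S$ contains $n$ distinct elements $u_1,\ldots,u_n$. Partition $\Sigma_q^n$ according to the values of
\[
\sum_{i=1}^nz_i\bmod(H+1)\qquad\text{and}\qquad\sum_{i=1}^nz_iu_i^{\,j}\in\F_p\quad(j\in[d-3]).
\]

Suppose that distinct words $z,z'$ in the same class differ in at most $d-1$ positions. Put $\mu(u_i)=z_i-z_i'$. Then $\sum_i|\mu(u_i)|\le H$, so the first check gives $\sum_i\mu(u_i)=0$. Thus $\mu$ is a pattern, and the other checks give $\sigma_1(\mu)=\cdots=\sigma_{k-2}(\mu)=0$. This contradicts the choice of $S$. So every class has minimum distance at least $d$, and the largest class has at least $q^n/\big((H+1)p^{d-3}\big)$ words.
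\end{IEEEproof}

\begin{remark}
The Hamming bound requires redundancy at least $\lfloor(d-1)/2\rfloor\log_q(n)-O(1)$. So the leading coefficient in Theorem~\ref{thm_codes} is optimal for $d=4$ and $d=5$. For $d=6$ it equals the coefficient in \cite{Dumer}, and for every $d$ it is smaller than the coefficient $d-3+\frac1{d-2}$ in \cite{YD}. Unlike those codes, ours are not linear. When $q$ is a prime power that is small compared with $d$, BCH codes remain better.
\end{remark}

\section{Conclusion}\label{sec_conc}
We gave two general constructions of sets without nontrivial solutions to an invariant equation. The first has exponent $1/(k-2)$, and so beats the greedy exponent for every equation. The second has exponent $1/(5s-2)$, which is the correct order of the worst-case exponent for any number of variables. The first construction also gives codes with redundancy coefficient $d-3$ over every alphabet.

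Neither construction uses the genus. An equation of genus one can have a large side, and for such an equation our bounds are far from the value $N^{1-o(1)}$ suggested by Ruzsa. The following problems remain open:
\begin{itemize}
\item finding a positive lower bound on the exponent that depends only on the genus;
\item closing the constant-factor gap in Theorem~\ref{thm_opt};
\item replacing the random function in Lemma~\ref{lem_hash} by an explicit one;
\item deciding whether some constant $c>0$ allows the redundancy coefficient $(1-c)d$ for all large $d$ and all fixed alphabets.
\end{itemize}

\end{document}
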